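\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\bi}{\mathbf i}
\DeclareMathOperator{\rk}{rk}

\subjclass[2020]{Primary 42C10; Secondary 42A20, 46E30, 11B30}
\keywords{Walsh--Paley system, almost everywhere convergence, Orlicz spaces, de la Vall\'ee Poussin means, polynomial Freiman--Ruzsa theorem}

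\begin{document}
\title[Walsh--Fourier expansions beyond $L\log L$]{Convergence of Walsh--Fourier Expansions beyond $L\log L$ and Zygmund's Smoothness Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Walsh--Fourier series, and their de la Vall\'ee Poussin means for every window sequence, converge almost everywhere in the Orlicz class $L\log L\,\exp(-c\sqrt{\log\log L})$. The same factor is gained in the logarithmic bound for the partial sums of an integrable function. We also show that an integral modulus of continuity of order $1/\log(1/\delta)$ implies almost everywhere convergence, which answers the Walsh form of a question of Zygmund. The proof uses the polynomial Freiman--Ruzsa theorem.
\end{abstract}

\maketitle

\section{Introduction}

It is not known how much integrability or smoothness forces a Fourier series to converge almost everywhere. In the trigonometric case, integrability alone is insufficient by Kolmogorov's example \cite{Kolmogorov}, whereas $L^p$ with $p>1$ is sufficient by the theorems of Carleson \cite{Carleson} and Hunt \cite{Hunt}. Antonov \cite{Antonov} reached $L\log L\log\log\log L$, and the recent preprint \cite{OpenAI} announces convergence in $L\log L$. Improving on Konyagin \cite{Konyagin}, Gabdullin \cite{Gabdullin} obtained divergence in Orlicz classes of order $o(t\sqrt{\log t})$. Two classical questions accompany this problem. Hardy \cite{Hardy} proved that the partial sums of an integrable function are $o(\log n)$ almost everywhere, and conjectured that this is sharp. Zygmund \cite[Ch.~XIII]{Zygmund} asked whether the sufficient condition
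\begin{equation}\label{eq:dini}
\int_0^1\omega_1(f,\delta)\,\frac{d\delta}{\delta}<\infty
\end{equation}
on the integral modulus of continuity can be weakened. Masyutin \cite{Masyutin} describes the history of both questions and the relation between them.

For the Walsh--Paley system, convergence in $L^2$ is due to Billard \cite{Billard}. It was extended to $L\log L\log\log L$ by Sj\"olin \cite{Sjolin} and to Antonov's class by Sj\"olin and Soria \cite{SS}; see also Di Plinio \cite{DiPlinio} and the survey \cite{Episkoposian}. Bochkarev \cite{Bochkarev} constructed everywhere divergent series in the classes of order $o(t\sqrt{\log t})$. Background on Walsh series may be found in \cite{SWS}.

Write $S_n(f)$ for the Walsh partial sums of $f\in L^1([0,1))$. A nondecreasing sequence of integers $1\le\lambda_n\le n$ gives the de la Vall\'ee Poussin means
\[
V_n^{(\lambda)}(f;x):=\frac1{\lambda_n+1}\sum_{k=n-\lambda_n}^nS_k(f;x).
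\]
Goginava \cite{Goginava} showed that they converge almost everywhere for all integrable $f$ when $n=O(\lambda_n)$, and that Bochkarev's divergence theorem persists for every other window sequence. He asked whether convergence holds in the borderline class $L\sqrt{\log L}$.

Our main result narrows the gap from the side of convergence. For an Orlicz function $\omega$, let $L_\omega([0,1))$ be the class of measurable $f$ with $\int_0^1\omega(|f|)<\infty$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the following assertions hold for
\[
\Lambda(t):=\log t\,\exp\bigl(-c\sqrt{\log\log t}\bigr)\qquad(t\ge4).
\]
\begin{itemize}
\item[(a)] Let $\omega$ be an Orlicz function with $t\Lambda(t)=O(\omega(t))$ as $t\to\infty$, and let $f\in L_\omega([0,1))$. Then, for almost every $x$ and every window sequence $\lambda$,
\[
S_n(f;x)\longrightarrow f(x)\qquad\text{and}\qquad V_n^{(\lambda)}(f;x)\longrightarrow f(x).
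\]
\item[(b)] If $f\in L^1([0,1))$, then $S_n(f;x)=o(\Lambda(n))$ for almost every $x$.
\item[(c)] If $f\in L^1([0,1))$ and $\|f-S_{2^k}(f)\|_1=O(1/\Lambda(2^k))$, then $S_n(f;x)\to f(x)$ for almost every $x$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (a) covers $L\log L/(\log\log L)^A$ for every $A$. Since $\|f-S_{2^k}(f)\|_1\le2\omega_1(f,2^{-k})$ for both the ordinary and the dyadic modulus, part (c) applies whenever $\omega_1(f,\delta)=O(1/\log(1/\delta))$. Thus neither Hardy's bound nor condition \eqref{eq:dini} is sharp for the Walsh system. We do not decide the borderline question of \cite{Goginava}, and our proof does not cover the trigonometric system.
\end{remark}

Several ingredients are adapted from earlier work. Lemma~\ref{lem:spread} is an approximate duality statement; the derivation of such statements from the polynomial Freiman--Ruzsa conjecture goes back to \cite{BZ,BLR}, and we use the flattening method of Bourgain and Gamburd \cite{BG}. Lemma~\ref{lem:sieve} is modelled on the set disjointness protocol of Babai, Frankl and Simon \cite{BFS}. Corollary~\ref{cor:weak} uses the usual selection of maximal tiles \cite{Billard,Sjolin,Thiele} and a martingale form of Chang's lemma \cite{Chang}.

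\section{Preliminaries and an auxiliary martingale inequality}

The letter $C$ denotes absolute constants. For $n=\sum n_k2^k$ with $n_k\in\{0,1\}$, the Walsh--Paley function is $w_n=\prod r_k^{n_k}$, where the $r_k$ are the Rademacher functions. Thus $w_nw_m=w_{n\oplus m}$, with $\oplus$ the dyadic sum. The operator $E_k:=S_{2^k}$ averages over dyadic intervals of length $2^{-k}$, and
\begin{equation}\label{eq:paley}
S_n(f)=w_n\sum_{k\ge0}n_k\,(E_{k+1}-E_k)(fw_n);
\end{equation}
see \cite{SWS}. Put $S^*f:=\sup_n|S_n(f)|$.

For $u,v\in\FF_2^d$ let $\chi(u,v):=(-1)^{u\cdot v}$, and for a measure $\alpha$ let $\widehat\alpha(u):=\int\chi(u,v)\,d\alpha(v)$. For subspaces $A,B$ put $\rk(A,B):=\dim A-\dim(A\cap B^\perp)$. This is the rank of the pairing on $A\times B$, so it is symmetric and monotone. Moreover,
\begin{equation}\label{eq:rank}
\rk(Z,T\cap B^\perp)=\rk(Z,T)-\rk(B,T)\qquad(B\subset Z).
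\end{equation}

Let $(\Omega,\PP)$ be a finite probability space without null points, with a filtration $\mathcal F_0\subset\dots\subset\mathcal F_N$ in which $\mathcal F_0$ is trivial. Set $\mathcal F_{N+1}:=\mathcal F_N$. We write $\PP_k$ and $\EE_k$ for conditioning on $\mathcal F_k$, and $I_k(x)$ for the atom of $\mathcal F_k$ containing $x$. The gain in Theorem~\ref{thm:main} comes from the following estimate.

\begin{proposition}\label{prop:main}
There is an absolute constant $c_1>0$ such that, for every $d\ge1$ and every $\phi:\Omega\to\FF_2^d$,
\begin{equation}\label{eq:main}
\EE\max_{u\in\FF_2^d}\sum_{k=1}^N\bigl|(\EE_k-\EE_{k-1})\chi(u,\phi)\bigr|^2\le C(d+N)\,e^{-c_1\sqrt{\log d}}.
\end{equation}
\end{proposition}

Let $\xi(x)$ be a maximizer in \eqref{eq:main} at the point $x$. We shall study $\chi(\xi(x),\phi(y))$ for pairs $x,y$ in the same atom. First we confine $\xi(x)$ and $\phi(y)$ to cosets in such a way that only pairs of cosets of small rank matter. Then we divide these pairs into cells, each of which contributes at most a constant times its weight times a rank. Each round of subdivision either reduces the total of these products by a fixed factor or eliminates a fixed proportion of the pairs. There is room for about $\sqrt{\log d}$ rounds.

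\subsection{Spread measures}

We use two known results. The first is the weighted Balog--Szemer\'edi--Gowers lemma \cite{BG,Tao}. If $\nu$ is a probability measure on $\FF_2^r$, $K\ge2$, and $\|\nu*\nu\|_{\ell^2}\ge\|\nu\|_{\ell^2}/K$, then some set $A$ satisfies
\[
|A+A|\le K^C|A|,\qquad |A|\le K^C\|\nu\|_{\ell^2}^{-2},\qquad \nu(A)\ge K^{-C}.
\]
The second is the theorem of Gowers, Green, Manners and Tao \cite{GGMT}. If $A\subset\FF_2^r$ is nonempty and $|A+A|\le K|A|$, then $A$ is covered by at most $2K^{12}$ cosets of a subspace of cardinality at most $|A|$.

Write $h(\nu):=-\log_2\|\nu\|_{\ell^2}^2$. Together, these results give a constant $C_0\ge1$ with the following property. If $h(\nu*\nu)\le h(\nu)+\Delta$ and $\Delta\ge2$, then some subspace $H$ satisfies
\begin{equation}\label{eq:pfr}
\dim H\le h(\nu)+C_0\Delta,\qquad h(\nu\bmod H)\le C_0\Delta.
\end{equation}

\begin{lemma}\label{lem:spread}
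There is $c_0\in(0,1/4)$ such that the following holds for large $d$ and $\Gamma:=d^{c_0}$. Let $\alpha,\beta$ be probability measures on cosets of subspaces $U,W\subset\FF_2^d$. Suppose that each gives mass less than $2^{-d/\Gamma^2}$ to every affine subspace of codimension at least $d/\Gamma$ in its coset. If $\rk(U,W)>9d/\Gamma$, then $\int|\widehat\beta|\,d\alpha\le1/d$.
\end{lemma}

\begin{proof}
Put $r=\rk(U,W)$. After translating the cosets and dividing by the kernels of the pairing, it suffices to bound
\[
\Xi:=\Bigl|\iint a(u)b(v)\chi(u,v)\,d\alpha(u)\,d\beta(v)\Bigr|,\qquad |a|,|b|\le1,
\]
where $\alpha,\beta$ now live on $\FF_2^r$ and satisfy the same hypothesis.

Let $\varepsilon=1/(7C_0)$, let $J$ be the least integer with $(1-\varepsilon)^J<\Gamma^{-2}$, and put $s=2^J\le C\Gamma^C$. We claim that $h(\alpha^{*s})>2r/3$. Suppose not. We construct subspaces $0=H_J\subset H_{J-1}\subset\dots\subset H_0$ such that $g_i:=h(\alpha^{*2^i}\bmod H_i)$ satisfies
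\[
\dim H_i+\tfrac43g_i\le\tfrac89r,\qquad g_{i-1}\le(1-\varepsilon)g_i.
\]
Given $H_i$, its codimension exceeds $d/\Gamma$, and hence $g_i\ge d/\Gamma^2$. Let $\nu=\alpha^{*2^{i-1}}\bmod H_i$, so that $h(\nu)\le g_i$. If $h(\nu)\le(1-\varepsilon)g_i$, take $H_{i-1}=H_i$. Otherwise \eqref{eq:pfr} with $\Delta=\varepsilon g_i$ gives $H_{i-1}$ with $\dim(H_{i-1}/H_i)\le8g_i/7$ and $g_{i-1}\le g_i/7$. This suffices because $\frac87+\frac4{21}=\frac43$. At the end we have $d/\Gamma^2\le g_0\le(1-\varepsilon)^Jd$, a contradiction.

The claim also holds for $\beta$. By Cauchy--Schwarz, $\Xi^2\le\int|\widehat\alpha|\,d(\beta*\beta)$. Hence $\Xi^{2s}\le\int\widehat\alpha^{\,s}\,d(\beta*\beta)=\int\widehat\beta^{\,2}\,d\alpha^{*s}$, and
\[
\Xi^{s^2}\le\int\widehat\beta^{\,s}\,d\alpha^{*s}\le2^{r/2}\|\alpha^{*s}\|_{\ell^2}\|\beta^{*s}\|_{\ell^2}\le2^{-r/6}.
\]
If $c_0$ is small enough, this gives $\Xi\le1/d$.
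\end{proof}

\subsection{Cells, labels and flags}

A \emph{triple} is a point $(k,x,y)$ with $0\le k\le N$ and $I_k(x)=I_k(y)$. We give it the mass
\[
\pi(k,x,y):=\PP(x)\PP(y)/\PP(I_k(x)).
\]
The total mass is $N+1$.

A \emph{cell} $Q$ consists of a time $k_0$, an atom $I$ of $\mathcal F_{k_0}$, a stopping time $t$ on $I$ with $k_0<t\le N+1$, sets $X,Y\subset I$, and numbers $a,b>0$ such that
\[
a/2\le\PP_k(X)\le2a,\qquad b/2\le\PP_k(Y)\le2b\qquad\text{on }I\cap\{k_0\le k<t\}.
\]
We identify $Q$ with the set of triples for which $x\in X$, $y\in Y$ and $k_0\le k<t(x)$. Its \emph{weight} is $\|Q\|:=ab\,\PP(I)$. Note that $a\PP(Y)\le2\|Q\|$.

A \emph{label} on $Y$ is any function $\zeta$ on $Y$. Its level set through $y$ is $Y_\zeta(y)$, and $H(\zeta)$ is its Shannon entropy under $\PP(\cdot\mid Y)$, with natural logarithms. A set $G\subset Q$ is \emph{$\zeta$-measurable} if membership in $G$ depends only on $k$, $x$ and $\zeta(y)$.

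A \emph{flag} on $Y$ is a family of subspaces $A_k(y)\subset\FF_2^d$, for $y\in Y$ and $k_0\le k<t(y)$, which is nonincreasing in $k$. A label $\zeta$ \emph{determines} $A$ if $A_k(y)$ depends only on $k$, $I_k(y)$ and $\zeta(y)$. We use the same term for the family of cosets $\phi+A$. A flag is \emph{common} if it depends only on $k$ and the atom. Every atom occurring in $Q$ meets both $X$ and $Y$, so a common flag is defined on both sets.

The \emph{instability} of a label is
\[
\cJ(Q,\zeta):=\int_Q\log\frac{q_{k+1}(y)}{q_k(y)}\,d\pi,\qquad q_k(y):=\PP\bigl(Y_\zeta(y)\mid I_k(y)\bigr).
\]
All these notions are defined on $X$ in the same way. For flags $B$ on $X$ and $A$ on $Y$, we regard $\rk(B,A)$ as the function $\rk(B_k(x),A_k(y))$ on triples.

Finally, for a label $\zeta$ on $Y$, let $m_k(x,y)$ be the average of $\chi(\xi(x),\phi(\cdot))$ over $Y_\zeta(y)\cap I_k(y)$. Define on $Q$
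\[
\sigma_\zeta:=|m_k-m_{k-1}|^2\quad(k>k_0),\qquad\sigma_\zeta:=4\quad(k=k_0).
\]
Thus $0\le\sigma_\zeta\le4$.

\begin{lemma}\label{lem:cells}
Let $Q$ be a cell, and let $\zeta,\eta$ be labels on $Y$.
\begin{itemize}
\item[(i)] $\cJ(Q,(\zeta,\eta))\le\cJ(Q,\zeta)+4\|Q\|H(\eta)$.
\item[(ii)] The cell can be \emph{split according to $\zeta$}: it has a partition into cells $Q'$, with $X'=X\cap I'$ and $Y'=Y_\zeta(y)\cap I'$ for some $y$, such that
\[
\sum\|Q'\|\le2\|Q\|+C_1\cJ(Q,\zeta),
\]
where $C_1$ is an absolute constant.
\item[(iii)] If $G\subset Q$ is $\zeta$-measurable and $0<\varepsilon\le1$, then
\[
\int_G\sigma_\zeta\,d\pi\le(1+\varepsilon)\int_G\sigma_{(\zeta,\eta)}\,d\pi+C\varepsilon^{-1}\|Q\|H(\eta).
\]
\item[(iv)] Let $U,W$ be flags on $X,Y$, and let $T\supset W$ be a common flag. Suppose that $\zeta$ determines $\phi+W$ and that a label $\zeta'$ on $X$ determines $\xi+U$. Then, for $D\ge1$,
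\[
\int_{\{\rk(U,T)\le D\}}\sigma_\zeta\,d\pi\le C\bigl(D\|Q\|+\cJ(Q,\zeta')\bigr).
\]
\end{itemize}
Assertions (i) and (ii) also hold with $X$ and $Y$ exchanged.
\end{lemma}

\begin{proof}
(i) Put $g_k(y)=\PP(\eta=\eta(y)\mid Y_\zeta(y)\cap I_k(y))$. The quantities $\EE_k[\mathbf 1_Y\log(g_{k+1}/g_k)]$ are nonnegative, being multiples of conditional mutual informations. By telescoping,
\begin{equation}\label{eq:telescope}
\sum_{k=k_0}^N\EE\bigl[\mathbf 1_Y\log(g_{k+1}/g_k)\bigr]\le\PP(Y)H(\eta).
\end{equation}
The difference of the two instabilities is this sum with the additional $\mathcal F_k$-measurable factors $\mathbf 1_{\{k<t\}}\PP_k(X)\le2a$.

(ii) Fix a level set $Y_0$ of $\zeta$ and put $q_k=\PP_k(Y_0)$. Let $s_0=k_0$. Let $s_{l+1}$ be the first $k>s_l$ with $q_k/q_{s_l}\notin[1/2,2]$, truncated at $t$. Each atom $I'\subset\{s_l<t\}$ at time $s_l$ that meets $Y_0$ gives a cell with stopping time $s_{l+1}$ and numbers $a$ and $q_{s_l}$. Its weight is $a\PP(Y_0\cap I')$. As $Y_0$ varies, these cells partition $Q$.

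Under $\PP(\cdot\mid Y_0)$, the sequence $1/q_k$ is a supermartingale. The function $\log z-1+1/z$ is nonnegative, and it is bounded away from zero outside $[1/2,2]$. Therefore
\[
\PP(s_{l+1}<t\mid Y_0)\le C\,\EE\bigl[\log(q_{s_{l+1}}/q_{s_l})\mid Y_0\bigr].
\]
Summing over $l$ and $Y_0$ bounds the total weight by $a\PP(Y)+Ca\,\EE[\mathbf 1_Y\log(q_t/q_{k_0})]$. The last term is at most $C\cJ(Q,\zeta)$, because $\EE_k[\mathbf 1_Y\log(q_{k+1}/q_k)]\ge0$ and $\PP_k(X)\ge a/2$ for $k<t$.

(iii) Let $\widetilde m_k$ correspond to $(\zeta,\eta)$. For $k>k_0$, the increment $m_k-m_{k-1}$ differs from the average of $\widetilde m_k-\widetilde m_{k-1}$ over $Y_\zeta(y)\cap I_k(y)$ by at most $\Delta_k(y)$. Here $\Delta_k(y)$ is the $\ell^1$ distance between the laws of $\eta$ on $Y_\zeta(y)\cap I_k(y)$ and on $Y_\zeta(y)\cap I_{k-1}(y)$. Pinsker's inequality and \eqref{eq:telescope} give $\sum_k\EE[\mathbf 1_Y\Delta_k^2]\le2\PP(Y)H(\eta)$. Now use $(u+v)^2\le(1+\varepsilon)u^2+2v^2/\varepsilon$, Jensen's inequality and $\PP_k(X)\le2a$.

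(iv) Let $s(x)$ be the first time at which $\rk(U_k(x),T_k)\le D$, if there is one. At most $2^D$ cosets of $T_s^\perp$ meet $\xi(x)+U_s(x)$. Let $v(x)$ be the index of the one containing $\xi(x)$, and put $v(x)=1$ if $s(x)$ is undefined. Then $H(v)\le D$. Split $Q$ according to $(\zeta',v)$. By (i) and (ii), it suffices to bound the integral over each new cell $Q'$ by $C\|Q'\|$.

In $Q'$ the flag $U$ is common, so the first time $s'$ in $Q'$ at which $\rk(U,T)\le D$ is a stopping time. There is a vector $u$, depending only on the atom at time $s'$, such that $\xi(x)\in u+T_{s'}^\perp$ for $x\in X'$. Put $u=0$ where $s'$ is not reached. If $k>s'$, the values of $\phi$ on $Y_\zeta(y)\cap I_{k-1}(y)$ lie in one coset of $T_{s'}$. Thus $\sigma_\zeta$ is unchanged when $\xi(x)$ is replaced by $u$. The resulting averages form a martingale on $Y'$ which is bounded by $1$ and does not depend on $x$. Consequently the times $k>s'$ contribute at most $2a'\PP(Y')\le4\|Q'\|$. The time $k=s'$ contributes at most $16\|Q'\|$.
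\end{proof}

We record a consequence of the definitions. Suppose that a cell is split according to a label on either side. Let $\zeta'$ be a label that refines it or lives on the other side. Then
\begin{equation}\label{eq:additive}
\sum\cJ(Q',\zeta')=\cJ(Q,\zeta').
\end{equation}
If $\zeta'$ lives on $Y$, the splitting does not decrease $\sigma_{\zeta'}$ at any triple.

\subsection{A sieve}

We produce labels by asking questions. Let $\zeta$ be a label on $Y$. At each time $k$, a point $y\in Y$ answers a succession of yes-or-no questions. The next question, or the decision to pass to time $k+1$, depends only on $k$, $I_k(y)$, $\zeta(y)$ and the previous answers.

Suppose that, conditionally on these data, each answer is ``yes'' with probability at least $p\in(0,1)$. Suppose also that no point answers ``yes'' more than $s$ times, where $s\ge1$. The procedure terminates, since each ``no'' shrinks the set of points with the same data. The string $\eta$ of all answers satisfies
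\begin{equation}\label{eq:entropy}
H(\eta)\le\log(2s)+2s\,\kappa(p),\qquad\kappa(p):=\sqrt{1-p}+\log(1/p).
\end{equation}
Indeed, the expected number of answers ``no'' is at most $s(1-p)/p$. Give a string with $l\le s$ answers ``yes'' and $z$ answers ``no'' the mass $p^{l+1}(1-p)^z/(s+1)$. These masses add up to at most $1$. Now \eqref{eq:entropy} follows from Gibbs' inequality and $\log\frac1{1-p}\le p/\sqrt{1-p}$.

The whole procedure up to time $k$ can be reconstructed from $I_k(y)$, $\zeta(y)$ and $\eta(y)$.

\begin{lemma}\label{lem:sieve}
In a cell $Q$, let $Z$ be a common flag, $B\subset Z$ a flag on $X$, and $A,F$ flags on $Y$. Suppose that a label $\zeta$ determines $A$. Let $D\ge r>0$, $R\ge0$ and $0<p<1$. Then there are a label $\eta$ on $Y$ and a flag $T\subset A$, determined by $(\zeta,\eta)$, with the following properties.
\begin{itemize}
\item[(i)] $H(\eta)\le\log(2D/r)+2\kappa(p)D/r$.
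\item[(ii)] If $G\subset\{\rk(Z,A)\le D\}$ is $\zeta$-measurable and $G':=G\cap\{\rk(B,T)>r\}$, then
\[
\pi\bigl(G'\cap\{\rk(B,F)\le R\}\bigr)\le p\,\pi(G').
\]
\item[(iii)] Let $W\subset A\cap F$ be a flag such that a label $\zeta'$ determines $\phi+W$. Then $\phi+(W\cap T)$ is determined by $(\zeta',\zeta,\eta,v)$ for some label $v$ with $H(v)\le1+RD/r$.
\end{itemize}
The same holds with $(X,\xi)$ and $(Y,\phi)$ exchanged.
\end{lemma}

\begin{proof}
At time $k$, let $T$ be the intersection of $A_k(y)$ with the annihilators of all subspaces accepted so far by $y$. Questions are asked only if $\rk(Z_k,A_k(y))\le D$. Look for a point $x\in X\cap I_k(y)$ such that $\rk(B_k(x),T)>r$ and the event
\[
\{y':\rk(B_k(x),F_k(y'))\le R\}
\]
has conditional probability at least $p$, given the current data. If there is one, take the first in a fixed ordering, ask whether $y$ lies in this event, and accept $B_k(x)$ if it does. Repeat until there is no such $x$, and let $T_k(y)$ be the resulting subspace.

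The number $\rk(Z_k,T)$ never increases, and by \eqref{eq:rank} each acceptance lowers it by more than $r$. There are therefore at most $D/r$ acceptances, and (i) follows from \eqref{eq:entropy}.

For fixed $k$ and $x$, membership in $G'$ depends only on the data of $y$ at the end of time $k$. Hence (ii) follows from the stopping rule.

If $B_k(x)$ is accepted at time $k$, then $\phi(y)+W_k(y)$ meets at most $2^R$ cosets of $B_k(x)^\perp$. Record which one contains $\phi(y)$. These records form a binary string $v$ of length at most $RD/r$. This proves (iii), since $\phi+(W\cap T)$ is the intersection of $\phi+W$ with the cosets recorded so far.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

The left side of \eqref{eq:main} is at most $4N$, so we may assume that $d$ is large. Let $\Gamma$ be as in Lemma~\ref{lem:spread}. Let $n$ be the largest odd integer for which $\tau:=16^n$ satisfies $\tau^{3n+6}\le\Gamma$. Then $n\asymp\sqrt{\log d}$. Put
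\[
D_j:=d\,\tau^{-3(j-1)}\qquad(1\le j\le n+1),
\]
so that $D_j\ge\tau^6$. We start with the cell of all triples, which has $X=Y=\Omega$ and weight $1$.

\medskip\noindent\emph{Step 1: reduction to pairs of small rank.}
Each $y$ begins with the coset $\FF_2^d$. At each time, look for an affine subspace of codimension at least $d/\Gamma$ in the current coset that contains $\phi$ with conditional probability at least $2^{-d/\Gamma^2}$. Ask whether it contains $\phi(y)$, and if so make it the current coset. Repeat as long as possible.

There are at most $\Gamma$ answers ``yes''. By \eqref{eq:entropy}, we obtain a flag $W^0$ such that $\phi+W^0$ is determined by a label of entropy at most $Cd/\Gamma$. Construct $U^0$ from $\xi$ in the same way, and put
\[
\cL_0:=\{\rk(U^0,W^0)\le9d/\Gamma\}.
\]
We claim that, for every label $\zeta$ determining $W^0$, the left side of \eqref{eq:main} is at most
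\begin{equation}\label{eq:reduction}
C\Bigl(\int_{\cL_0}\sigma_\zeta\,d\pi+\Gamma+H(\zeta)+N/d\Bigr).
\end{equation}

Fix $x$, take conditional expectations in $y$, and evaluate them at $x$. Let $\ell_k$ be the indicator of $\cL_0$ at time $k$. Then
\[
\EE_k\chi(\xi(x),\phi)=\EE_k[m_k\ell_k]+e_k(x),\qquad e_k(x):=\EE_k[\chi(\xi(x),\phi)(1-\ell_k)].
\]
Condition $x$ and $y$ on the atom and on their answers up to the end of time $k$. Lemma~\ref{lem:spread} then gives $\EE|e_k|^2\le\EE|e_k|\le1/d$. The increment of the main term is
\[
\EE_k[(m_k-m_{k-1})\ell_k]+\EE_k[m_{k-1}(\ell_k-\ell_{k-1})]+(\EE_k-\EE_{k-1})[m_{k-1}\ell_{k-1}].
\]
Square these terms, sum over $k$ and average in $x$. The first gives at most $\int_{\cL_0}\sigma_\zeta\,d\pi$. The second gives at most $2\Gamma$, because each of the two flags changes at most $\Gamma$ times at each point. The third gives at most $2H(\zeta)$ by Pinsker's inequality, because $m_{k-1}\ell_{k-1}$ is a function of $\zeta$ on $I_{k-1}(x)$. This proves \eqref{eq:reduction}.

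\medskip\noindent\emph{Step 2: a chain of flags.}
From now on, flags $A^l$ and labels $\zeta^l$ live on $X$ for even $l$ and on $Y$ for odd $l$. Put $A^0=A^1=\FF_2^d$, and let $\zeta^1$ be constant.

For each odd $l$ with $2\le l\le n+1$, apply Lemma~\ref{lem:sieve} with a constant label and
\[
A=Z=\FF_2^d,\quad B=U^0,\quad F=W^0,\quad D=d,\quad r=D_l/\tau^2,\quad R=9d/\Gamma,\quad p=1/\tau.
\]
For even $l$, do the same with the sides exchanged. Let $A^l$ be the intersection of the resulting flags with indices $l,l-2,\dots$, and let $\zeta^l$ consist of their labels. Then
\[
H_l:=H(\zeta^l)\le Cn\tau^2d/D_l\qquad(1\le l\le n+1).
\]

Put $W=A^{n+2}:=W^0\cap A^n$ and $U=A^{n+3}:=U^0\cap A^{n+1}$. By Lemma~\ref{lem:sieve}(iii), there are labels $\zeta^{n+2}$ and $\zeta^{n+3}$ which determine $\phi+W$ and $\xi+U$ and refine all earlier labels on their sides. Their entropies are at most
\[
Cd/\Gamma+C(n+d/\Gamma)\tau^{3n+2}\le d/\tau.
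\]

Let $\cL$ be the set of triples on which, for all $2\le l\le n+1$,
\begin{equation}\label{eq:light}
\rk(A^l,W)\le D_l/\tau^2\quad(l\text{ even}),\qquad\rk(U,A^l)\le D_l/\tau^2\quad(l\text{ odd}).
\end{equation}
This set is $\zeta^{n+2}$-measurable, and Lemma~\ref{lem:sieve}(ii) gives
\begin{equation}\label{eq:lost}
\pi(\cL_0\setminus\cL)\le n(N+1)/\tau.
\end{equation}
The set $\cL$ and the numbers $H_l$ now stay fixed. Flags will only be shrunk and labels only refined, so \eqref{eq:light} remains true on $\cL$.

\medskip\noindent\emph{Step 3: the inductive hypotheses.}
Define $p_0\in(0,1)$ by $8C_1\kappa(p_0)=1/8$. Set
\[
p_i:=4^{-i}p_0,\qquad\beta_i:=\tfrac18+8C_1\kappa(p_i)\qquad(i\ge0),
\]
and
\[
K_0:=1,\qquad K_i:=1+2^{-i}(p_{i-1}^{-1}-1)\qquad(i\ge1).
\]
Then $1/4=\beta_0\le\beta_i\le C(1+i)$. For $i\ge1$ we have $K_i>1$ and $K_i\ge2^{i-2}$. By dominated convergence, there is an absolute constant $m$ such that
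\begin{equation}\label{eq:m}
\sum_{i\ge0}\beta_iK_i^{-m}\le\tfrac12.
\end{equation}

For a word $\bi=(i_1,\dots,i_{j-1})$ with $1\le j\le n+1$ and letters in $\{0,\dots,2n\}$, put
\[
\beta_\bi:=\prod_l\beta_{i_l},\qquad K_\bi:=\prod_lK_{i_l},\qquad\Theta_\bi:=\beta_\bi d/D_j.
\]
We construct a family $\mathcal Q_\bi$ of disjoint cells and a subset $G_\bi$ of their union. Each cell carries flags $A^l$ for $j-1\le l\le n+3$ and labels $\zeta^l$ for $j\le l\le n+3$. We continue to write $W=A^{n+2}$ and $U=A^{n+3}$. We require the following.
\begin{itemize}
\item[(A)] $A^{l+2}\subset A^l$, the flag $A^{j-1}$ is common, $\zeta^l$ determines $A^l$, and $\zeta^{l+2}$ refines $\zeta^l$. The last two labels determine $\phi+W$ and $\xi+U$.
\item[(B)] On $G_\bi$ we have $\rk(A^{j-1},A^j)\le D_j$. Within a cell, membership in $G_\bi$ depends only on the time, the atom and the values of $\zeta^j$ and $\zeta^{j+1}$.
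\item[(C)] With sums over $Q\in\mathcal Q_\bi$,
\begin{gather*}
\sum\|Q\|\le\Theta_\bi,\qquad\sum\cJ(Q,\zeta^l)\le4H_l+\tau^2\Theta_\bi\quad(j\le l\le n+1),\\
\sum\cJ(Q,\zeta^{n+3})\le n^28^j\beta_\bi d/\tau.
\end{gather*}
\end{itemize}
For the empty word, these hold by Step 2 and Lemma~\ref{lem:cells}(i), with $G_\emptyset$ the set of all triples. Define
\[
\nu_\bi:=\sum_{Q\in\mathcal Q_\bi}\int_{Q\cap G_\bi\cap\cL}\sigma_{\zeta^{n+2}}\,d\pi.
\]

\medskip\noindent\emph{Step 4: one round.}
Let $\bi$ have length $j-1<n$. We describe the case of odd $j$; for even $j$ the sides are exchanged. In each cell we apply Lemma~\ref{lem:sieve} several times, always with
\[
Z=A^{j-1},\qquad A=A^j,\qquad B=A^{j+1},\qquad\zeta=\zeta^j,\qquad D=D_j.
\]
The other parameters and the names of the outputs are
\[
\begin{array}{cccc|l}
F&r&R&p&\text{output}\\\hline
W&D_{j+1}/\tau&D_{j+1}/\tau^2&1/\tau&T^*,\ \eta^*\\
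T^*&D_{j+1}&D_{j+1}/\tau&p_i&T^i,\ \eta^i\quad(0\le i\le2n).
\end{array}
\]
Put $\mathcal E:=\{\rk(B,T^*)\le D_{j+1}/\tau\}$. Let $G_{\bi i}$ be the part of $G_\bi\cap\mathcal E$ on which $i$ is the least index with $\rk(B,T^i)\le D_{j+1}$.

By (B), Lemma~\ref{lem:sieve}(ii) applies to $G_\bi$ in each cell. Use it for $T^*$, together with \eqref{eq:light}, and for $T^{2n}$, noting that $p_{2n}\le1/\tau$. This gives
\begin{equation}\label{eq:uncovered}
\pi\Bigl((G_\bi\cap\cL)\setminus\bigcup_iG_{\bi i}\Bigr)\le2\pi(G_\bi)/\tau.
\end{equation}
For $i\ge1$, let $G'=G_\bi\cap\{\rk(B,T^{i-1})>D_{j+1}\}$. Then $G_{\bi i}\subset G'\cap\mathcal E$ and $\pi(G'\cap\mathcal E)\le p_{i-1}\pi(G')$. Hence
\[
(p_{i-1}^{-1}-1)\,\pi(G_{\bi i})\le\pi(G'\setminus\mathcal E)\le\pi(G_\bi\setminus\mathcal E).
\]
Multiply by $2^{-i}$, sum, and add $\sum_i\pi(G_{\bi i})\le\pi(G_\bi\cap\mathcal E)$. We obtain
\begin{equation}\label{eq:mass}
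\sum_iK_i\,\pi(G_{\bi i})\le\pi(G_\bi).
\end{equation}

Append $(\eta^*,\eta^0,\dots,\eta^{2n})$ to each of $\zeta^{j+2},\zeta^{j+4},\dots$. The appended label has entropy at most $Cn\tau^4$. To the last label on this side, also append the labels supplied by Lemma~\ref{lem:sieve}(iii), first for $W$ and $T^*$, and then for $W\cap T^*$ and each $T^i$. The last label then determines all the families $\phi+(W\cap T^*\cap T^i)$. The total entropy appended to it is at most $CnD_j/\tau$.

Form $\mathcal Q_{\bi i}$ by splitting every cell according to $(\zeta^j,\eta^i)$. In the new cells, replace $A^j$ by $T^i$, which is now common, and intersect $A^{j+2},A^{j+4},\dots$ with $T^*\cap T^i$. Properties (A) and (B) hold by construction.

We verify (C). Since $\beta_\bi\ge4^{-n}$, we have $H_j\le Cn4^n\tau^2\Theta_\bi=o(\tau^3)\Theta_\bi$ as $d\to\infty$. By Lemmas~\ref{lem:cells} and~\ref{lem:sieve}(i), the new total weight is at most
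\[
2\Theta_\bi+C_1\Bigl(4H_j+\tau^2\Theta_\bi+4\Theta_\bi\bigl(\log(2\tau^3)+2\kappa(p_i)\tau^3\bigr)\Bigr)\le\beta_i\tau^3\Theta_\bi=\Theta_{\bi i}.
\]
By Lemma~\ref{lem:cells}(i) and \eqref{eq:additive}, the total instability of $\zeta^l$ grows by at most $Cn\tau^4\Theta_\bi$ for $j<l\le n+1$. That of $\zeta^{n+3}$ grows by at most $Cn\beta_\bi d/\tau$. Both increases are allowed by (C), because $\Theta_{\bi i}\ge\tau^3\Theta_\bi/4$ and $\beta_{\bi i}\ge\beta_\bi/4$.

Finally, apply Lemma~\ref{lem:cells}(iii) with $\varepsilon=1/n$ to the refinement of $\zeta^{n+2}$. This is needed only for odd $j$. By \eqref{eq:uncovered}, and since splitting does not decrease $\sigma$,
\begin{equation}\label{eq:recursion}
\nu_\bi\le\Bigl(1+\frac1n\Bigr)\sum_i\nu_{\bi i}+\frac C\tau\bigl(\pi(G_\bi)+n^2\beta_\bi d\bigr).
\end{equation}

\medskip\noindent\emph{Step 5: summation.}
Put $\vartheta:=2^{-n/(m+1)}$. Starting from the empty word, apply \eqref{eq:recursion} until either $\vartheta K_\bi\ge1$ or $\bi$ has length $n$. The accumulated factors $1+1/n$ have product at most $e$.

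If $\vartheta K_\bi\ge1$, then $\nu_\bi\le4\vartheta K_\bi\pi(G_\bi)$. By \eqref{eq:mass}, the terminal words of this kind contribute at most $4\vartheta(N+1)$ in total.

By \eqref{eq:m}, the words of length $l$ with $\vartheta K_\bi<1$ satisfy
\begin{equation}\label{eq:beta}
\sum\beta_\bi\le\vartheta^{-m}2^{-l}.
\end{equation}
For a word of length $n$, the flag $A^n\supset W$ is common, and $\rk(U,A^n)\le D_{n+1}$ on $G_\bi$. Lemma~\ref{lem:cells}(iv) and (C) give $\nu_\bi\le C\beta_\bi d$. Hence the remaining terminal words contribute at most $C\vartheta^{-m}2^{-n}d=C\vartheta d$.

By \eqref{eq:mass} and \eqref{eq:beta}, the error terms in \eqref{eq:recursion} add up to at most
\[
C\tau^{-1}\bigl(n(N+1)+n^22^nd\bigr)\le C\vartheta(N+d).
\]
Thus $\nu_\emptyset\le C\vartheta(N+d)$. Combining this with \eqref{eq:lost} and \eqref{eq:reduction}, where $\zeta$ is the label $\zeta^{n+2}$ of Step 2, proves \eqref{eq:main}.\qed

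\subsection{A maximal inequality for Walsh sums}

We need an exponential estimate for martingale transforms.

\begin{lemma}\label{lem:exp}
Let $(M_k)_{k\ge k_0}$ be a real dyadic martingale on a dyadic interval $I$ of length $2^{-k_0}$. Let $n_k\in\{0,1\}$, let $k_0=t_0\le\dots\le t_{N+1}=\infty$ be stopping times, and let $\delta,z>0$. Put $P_k=M_{t_i}$ for $t_i\le k<t_{i+1}$. Outside a set of measure at most $2e^{-z}|I|$,
\[
\Bigl|\sum_{k_0\le k<b}n_k(M_{k+1}-M_k)\Bigr|\le4\delta z+\frac1{2\delta}\sum_i(M_{t_{i+1}\wedge b}-M_{t_i\wedge b})^2
\]
for every $b$ such that $|M_k-P_k|\le\delta$ for $k_0\le k<b$.
\end{lemma}

\begin{proof}
Put $\Delta_k=M_{k+1}-M_k$ and $a_k=\pm n_k/(4\delta)-(M_k-P_k)/(4\delta^2)$. Since $\cosh u\le e^{u^2/2}$, the process $\exp\sum_{k<b}(a_k\Delta_k-\frac12a_k^2\Delta_k^2)$ is a supermartingale for either sign. Outside a set of measure at most $2e^{-z}|I|$, neither process ever exceeds $e^z$. For the stated $b$ we have $|a_k|\le1/(2\delta)$ when $k<b$. It remains to substitute
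\[
-2\sum_{k<b}(M_k-P_k)\Delta_k=\sum_{k<b}\Delta_k^2-\sum_i(M_{t_{i+1}\wedge b}-M_{t_i\wedge b})^2.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:weak}
There is an absolute constant $c_2>0$ such that, for $q\ge2$ and $\|f\|_\infty\le2^q$,
\[
\bigl|\bigl\{S^*f>Cq\,e^{-c_2\sqrt{\log q}}\bigr\}\bigr|\le C\|f\|_1.
\]
\end{corollary}

\begin{proof}
Put $c_2=\min(c_1,1)/9$ and $\delta=e^{-c_2\sqrt{\log q}}$, so that $\delta^2q\ge1$. We may assume that $f\ge0$. It suffices to treat $n<2^K$ uniformly in $K$, and then we may assume that $f=E_Kf$. Write $\langle g\rangle_I$ for the mean of $g$ on $I$, and put $M_k^n=E_k(fw_n)$. We discard the set $\{\sup_kE_kf>1\}$, of measure at most $\|f\|_1$. At the remaining points, $|M_k^n|\le1$.

\medskip\noindent\emph{Step 1: few frequencies generate the large coefficients.}
The maximal dyadic intervals $J$ with $\langle f\rangle_J>\delta$ have total length at most $\|f\|_1/\delta$. We may therefore discard a set of measure $C\delta|J|$ from each. Fix one of them with $\langle f\rangle_J\le1$; the others have already been discarded.

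Descend through the dyadic intervals $I\subset J$ of length $2^{-k}\ge2^{-K}$, as long as $\langle f\rangle_I\le1$. On each $I$, select frequencies $\gamma<2^K$ one at a time, for as long as possible, subject to two conditions. First, $|\langle fw_\gamma\rangle_I|>\delta$. Second, $\gamma$ lies outside the $\oplus$-span of the integers below $2^k$ and the frequencies already selected on $I$ and its ancestors. Stop selecting along a branch when it has $d:=\lceil q\delta^{-3}\rceil$ frequencies.

Let $\gamma_1(y),\dots,\gamma_{\ell(y)}(y)$ be the frequencies selected at $y$, and let $\varepsilon_i$ be the signs of the corresponding means. Put
\[
g:=\sum_{i\le\ell}\bigl(\delta\varepsilon_iw_{\gamma_i}-\delta^2/2\bigr).
\]
The first condition and the bound $\langle f\rangle_I\le1$ give $\langle fg\rangle_J\ge\delta^2\langle\ell\rangle_J/2$. Also $e^g\le\prod_{i\le\ell}(1+\varepsilon_iw_{\gamma_i}\tanh\delta)$. This product has mean $1$, because the second condition makes each new character orthogonal, on its interval, to the product of the earlier factors. From $fg\le f\log f+e^g$ we get $\langle\ell\rangle_J\le2(q+1)/\delta^2$. We may thus discard $\{\ell=d\}$.

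\medskip\noindent\emph{Step 2: application of Proposition~\ref{prop:main}.}
On $J$, let $\rho$ be the first time from the level of $J$ onward at which $E_kf>1$, or $K$ if there is none. Then $E_\rho f\le2$. Give $J\times\{\pm1\}$ the probability density
\[
\tfrac12\bigl(1-\tfrac12E_\rho f(y)\bigr)+\tfrac12f(y)\mathbf 1_{\{s=1\}}
\]
with respect to normalized Lebesgue measure times counting measure. On dyadic intervals up to time $\rho$, its first marginal agrees with normalized Lebesgue measure. Let $\phi(y,s)\in\FF_2^{d+1}$ encode the signs $s,w_{\gamma_1(y)}(y),\dots,w_{\gamma_{\ell(y)}(y)}(y)$, with the unused coordinates zero. Everything is constant on intervals of length $2^{-K}$, so the space is effectively finite.

For $k\le\rho$, let $\mu_k$ be the law of $\phi$ given the dyadic interval of length $2^{-k}$. Let $t_0$ be the level of $J$. Let $t_{i+1}$ be the first $k>t_i$ with $\|\mu_k-\mu_{t_i}\|_{\ell^1}>\delta$, truncated at $\rho$. Pinsker's inequality gives $\EE\sum_i\|\mu_{t_{i+1}}-\mu_{t_i}\|_{\ell^1}^2\le2(d+1)$. With $N:=\lceil d\delta^{-3}\rceil$, we may therefore discard $\{t_N<\rho\}$.

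Proposition~\ref{prop:main}, applied to the filtration at the times $t_i$, gives
\[
\EE\max_u\sum_{i<N}|\widehat\mu_{t_{i+1}}(u)-\widehat\mu_{t_i}(u)|^2\le Cq\delta^{-6}\delta^9.
\]
Discard the set where this maximum exceeds $q\delta^2$.

Let $x$ be a remaining point, so that $t_N(x)=\rho(x)=K$. Suppose that $x\in I\subset J$, $|I|=2^{-k_0}$ and $|\langle fw_m\rangle_I|>\delta$. By Step 1, on $I$ the function $w_m$ is, up to sign, a product of selected characters. Hence, for some $u$ and a fixed sign,
\begin{equation}\label{eq:model}
M_k^m(x)=\pm2\,\widehat\mu_k(u)\qquad(k_0\le k\le K),
\end{equation}
where $\mu_k$ is evaluated at $x$.

\medskip\noindent\emph{Step 3: maximal tiles.}
A \emph{tile} is a pair $(I,m)$, where $I$ is a dyadic interval of length $2^{-k}\ge2^{-K}$ and $0\le m<2^K$ is a multiple of $2^k$. A tile $(I',m')$ at level $k'$ lies \emph{below} $(I,m)$ if $I'\subset I$ and $m'=2^{k'}\lfloor m2^{-k'}\rfloor$. For $j\ge0$, put $\delta_j=2^{-j}\delta$. Let $\mathcal T_j$ consist of the maximal tiles with $|\langle fw_m\rangle_I|>\delta_j$. The functions $w_m\mathbf 1_I$ attached to incomparable tiles are orthogonal, so
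\[
\sum_{(I,m)\in\mathcal T_j}|I|\le\delta_j^{-2}\|f\|_2^2\le\delta_j^{-2}2^q\|f\|_1.
\]

For each $(I,m)\in\mathcal T_j$, apply Lemma~\ref{lem:exp} to $M^m$ on $I$, with the digits of $m$ as multipliers, with $4\delta_j$ in place of $\delta$, and with $z=3q+2j$. For $j\ge1$, use no intermediate stopping times. For $j=0$, the interval $I$ lies in some $J$, and we use the times $t_i\vee k_0$, $0\le i\le N$. The exceptional sets have total measure at most $C\|f\|_1$, and we discard them.

Fix a remaining point $x$ and $n<2^K$. Let $p_k$ be the tile at level $k$ whose interval contains $x$ and whose frequency is $2^k\lfloor n2^{-k}\rfloor$. Let $j(k)$ be the least $j$ such that $p_k$ lies below a member of $\mathcal T_j$, or $\infty$ if there is none. This function is nonincreasing. If $j(k)\ge1$, then $|M_k^n(x)|\le2\delta_{j(k)}$, where $\delta_\infty=0$. Thus the terms of \eqref{eq:paley} with $j(k+1)\ne j(k)$ contribute at most $C$, and those with $j(k+1)=\infty$ vanish.

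Suppose that $j(k)=j<\infty$ exactly for $a\le k\le b$. Choose $(I,m)\in\mathcal T_j$ above $p_a$, with $|I|=2^{-k_0}$. The digits of $n$ and $m$ agree from position $a$ onward, so at $x$
\[
\sum_{a\le k<b}n_k(M_{k+1}^n-M_k^n)=\pm\sum_{a\le k<b}m_k(M_{k+1}^m-M_k^m).
\]
This is a difference of two sums of the kind estimated in Lemma~\ref{lem:exp}.

If $j\ge1$, then $|M_k^m(x)|\le2\delta_j$ for $k_0\le k\le b$, since the corresponding tiles lie above $p_b$. The lemma gives the bound $C\delta_j(q+j)$.

If $j=0$, the hypothesis of the lemma follows from \eqref{eq:model} and the definition of the $t_i$. The sum of squares is at most $4q\delta^2+8$, since at most two blocks are incomplete. The lemma gives the bound $C\delta q$.

Summing over $j$, we obtain $|S_n(f;x)|\le C\delta q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Put $c=c_2/2$ and $N_j=2^{2^j}$. The function $\Lambda$ varies by a bounded factor on $[N_{j-1},N_j]$. For $q=2^{j+1}$, the threshold $\psi:=Cqe^{-c_2\sqrt{\log q}}$ in Corollary~\ref{cor:weak} is $O(j^{-4}\Lambda(N_j))$.

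If $\|g\|_\infty\le N_j$, $z\ge j^{-2}$ and $j$ is large, then $\|\psi g/z\|_\infty\le2^q$. Applying the corollary to $\psi g/z$ gives an absolute $j_0$ such that
\begin{equation}\label{eq:block}
|\{S^*g>z\}|\le\frac{C\Lambda(N_j)}{j^4z}\|g\|_1\qquad(j\ge j_0,\ \|g\|_\infty\le N_j,\ z\ge j^{-2}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Write $f=\sum_{j\ge j_0}f_j$, where $f_{j_0}=f\mathbf 1_{\{|f|\le N_{j_0}\}}$ and $f_j=f\mathbf 1_{\{N_{j-1}<|f|\le N_j\}}$ for $j>j_0$. The hypothesis gives $\sum_j\Lambda(N_j)\|f_j\|_1<\infty$. By \eqref{eq:block} and the Borel--Cantelli lemma, for almost every $x$ we have $S^*f_j(x)\le j^{-2}$ for all large $j$.

Each $f_j$ is bounded, so $S_n(f_j)\to f_j$ almost everywhere by Billard's theorem \cite{Billard}. Since $S_n(f)=\sum_jS_n(f_j)$, dominated convergence in $j$ yields $S_n(f;x)\to f(x)$ almost everywhere.

For any window sequence, $V_n^{(\lambda)}$ is an average of partial sums in which the weight of each fixed $S_k$ tends to zero. Hence $V_n^{(\lambda)}(f;x)\to f(x)$ at the same points.
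\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We may assume that $\|f\|_1\le1$. Then $g_j:=S_{N_j}(f)$ satisfies $\|g_j\|_1\le1$ and $\|g_j\|_\infty\le N_j$, and $S_n(f)=S_n(g_j)$ for $n\le N_j$. Apply \eqref{eq:block} with $z=\Lambda(N_j)/j$. By the Borel--Cantelli lemma, for almost every $x$ and all large $j$,
\[
\max_{N_{j-1}\le n\le N_j}|S_n(f;x)|\le\Lambda(N_j)/j.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
We may assume that $\|f\|_1\le1/2$. Then $g_j:=S_{N_j}(f)-S_{N_{j-1}}(f)$ satisfies $\|g_j\|_\infty\le N_j$ and $\|g_j\|_1=O(1/\Lambda(N_j))$. By \eqref{eq:block} with $z=1/j$ and the Borel--Cantelli lemma, $S^*g_j\to0$ almost everywhere. For $N_{j-1}\le n\le N_j$,
\[
S_n(f)=S_{N_{j-1}}(f)+S_n(g_j).
\]
The first term tends to $f$ almost everywhere by martingale convergence.
\end{proof}

\begin{question}
Does \eqref{eq:main} hold with $d^{-\varepsilon}$ in place of $e^{-c_1\sqrt{\log d}}$ for some $\varepsilon>0$? By the arguments above, this would give almost everywhere convergence of Walsh--Fourier series in $L(\log L)^\alpha$ for some $\alpha<1$.
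\end{question}

\section*{Conflicts of Interest}
None.

\section*{Data Availability}
No data were used.

\end{document}
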